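# Conjugate gradients in finite precision: sharp backward stability and the Chebyshev rate at minimal precision

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ be symmetric positive definite with condition number $\kappa$. Run the Hestenes–Stiefel conjugate gradient method (CG), without reorthogonalization, with vector operations of relative accuracy $\varepsilon$.

We prove that, until the error has dropped by a factor $\tau$, the computed run has the step lengths and residual norms of an exact CG run on a larger problem. The eigenvalues of that problem are within relative distance $O(\varepsilon\kappa\log(e/\tau))$ of those of $A$. The number of iterations does not enter this bound.

It follows that CG converges at the Chebyshev rate as soon as $\varepsilon\kappa$ is below an absolute constant. The threshold and the backward error bound are optimal up to constants in the standard normwise error model.

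## 1. Introduction

### 1.1 The problem

Let $A\in\mathbb R^{n\times n}$ be symmetric positive definite, with extreme eigenvalues $\ell\le L$ and $\kappa=L/\ell$. Let $Ax_*=b\neq0$, and write $\|v\|_B^2=v^TBv$.

In exact arithmetic, CG [HS] reduces $\|x_*-x_k\|_A$ by a factor $\tau$ within $\lceil\frac12\sqrt\kappa\log(2/\tau)\rceil$ steps. The classical proof uses orthogonality of all the residuals, which rounding destroys. How much precision does CG need in order to keep this rate?

We study the usual implementation. It starts from $x_0=0$, $r_0=p_0=b$, stops if a residual is zero, and computes

$$
\begin{aligned}
&\tilde\rho_j=\mathrm{fl}(r_j^Tr_j),\qquad q_j=\mathrm{fl}(Ap_j),\qquad a_j=\mathrm{fl}\big(\tilde\rho_j/\mathrm{fl}(p_j^Tq_j)\big),\\
&x_{j+1}=\mathrm{fl}(x_j+a_jp_j),\qquad r_{j+1}=\mathrm{fl}(r_j-a_jq_j),\\
&p_{j+1}=\mathrm{fl}\big(r_{j+1}+\mathrm{fl}(\tilde\rho_{j+1}/\tilde\rho_j)\,p_j\big).
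\end{aligned}
$$

We assume only that scalar division has relative error at most $\varepsilon$, and that

$$
\begin{aligned}
|\mathrm{fl}(x^Ty)-x^Ty|&\le\varepsilon\|x\|\|y\|,\\
\|\mathrm{fl}(x+ay)-(x+ay)\|&\le\varepsilon(\|x\|+|a|\|y\|),\\
\|\mathrm{fl}(Ay)-Ay\|&\le\varepsilon L\|y\|.
\end{aligned}\tag{1}
$$

We also allow $\|p_0-r_0\|\le\varepsilon\|r_0\|$. Barring underflow and overflow, floating point arithmetic with unit roundoff $u$ satisfies (1) with $\varepsilon=O(n^{3/2}u)$ [Hi].

### 1.2 Previous results

**Enlarged exact problems.** Building on Paige [P1], Greenbaum [G1] showed that slightly perturbed Lanczos and CG recurrences behave like exact ones for a larger matrix, with eigenvalues in small intervals around those of $A$. Her widths are a fractional power of the local error, times polynomial factors. Experiments suggest much smaller widths [GS]. Which CG variants satisfy her hypotheses is studied in [GLC].

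Paige [P2] proved an augmented stability theorem for Lanczos. In 2026, Chen [Ch] gave a short Greenbaum-type theorem for the three-term Lanczos recurrence, with polynomial factors in the iteration count $k$ suppressed. Sinha [Si] gave a block version.

**Lanczos-based solvers.** Druskin, Greenbaum and Knizhnerman [DGK] and Musco, Musco and Sidford [MMS] proved Chebyshev-type bounds. Their precision requirements also carry polynomial factors in $k$. In bits, they give $O(\log(n\kappa/\tau))$.

**The CG recurrences themselves.** Bollen [Bo] proved convergence at rates of steepest-descent type. Bake, Carson and Ma [BCM] bound the errors reached after sufficiently many steps. Sinha [Si] gives a precision sufficient for success within $n$ steps, and CG convergence bounds under additional perturbation and transfer hypotheses. His convergence theorem for steepest descent with dense $A$ assumes that $\varepsilon\kappa^2$ is small. Several questions about CG in finite precision are listed as open in [Am, §2.6].

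The approach through enlarged problems meets a barrier. A spectral widening of $k^d\varepsilon L$ is harmless only if $k^d\varepsilon\kappa\ll1$. Since $k\approx\sqrt\kappa$, even $d=1$ requires $\varepsilon\kappa^{3/2}\ll1$. Moreover, Proposition 3 below shows that $d<1$ is impossible. To my knowledge, no earlier result gives the accelerated rate under the natural condition $\varepsilon\kappa\ll1$.

### 1.3 New results

We pass the barrier by bounding the backward error in terms of the progress made, in place of the number of steps. Put $\rho_j=\|r_j\|^2$, $E_j=r_j^TA^{-1}r_j$, and

$$\Lambda_k=\min\Big\{k,\ 1+\max_{j<k}\log(E_0/E_j)\Big\}.$$

Let $A_\infty=A\oplus A\oplus\cdots$ act on the space $\ell^2(\mathbb R^n)$ of square-summable sequences. For bounded positive semidefinite operators on a common Hilbert space, define

$$\operatorname{dist}(H,H')=\sup_{\ell\le\sigma\le L}\big\|\sigma(H+\sigma)^{-1}-\sigma(H'+\sigma)^{-1}\big\|.$$

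**Theorem 1 (backward stability).** There are absolute constants $c_0,C_0>0$ with the following property. Let $k\ge1$. Suppose that $r_0,\dots,r_{k-1}$ have been computed and are nonzero, and that $\varepsilon\kappa\Lambda_k\le c_0$. Put $\delta=C_0\varepsilon\kappa\Lambda_k$. Then $x_k$ and $r_k$ are computed without breakdown, and

$$\|b-Ax_k-r_k\|_{A^{-1}}\le\delta\|x_*\|_A.\tag{2}$$

If $r_k\ne0$, there is a bounded positive definite operator $\hat A$ on $\ell^2(\mathbb R^n)$ such that:

1. $\operatorname{dist}(\hat A,A_\infty)\le\delta$, and the spectrum of $\hat A$ lies in $\Sigma_\delta=\bigcup_{\lambda\in\operatorname{spec}A}[e^{-\delta}\lambda,e^{\delta}\lambda]$.
2. Exact CG for $\hat A\hat x=(b,0,0,\dots)$, started at zero, has step lengths exactly $a_0,\dots,a_{k-1}$ and residual norms exactly $\|r_0\|,\dots,\|r_k\|$.
3. For each $j\le k$, its error in the $\hat A$-norm is within a factor $e^{\pm\delta}$ of $\|r_j\|_{A^{-1}}$.

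The spectral inclusion and statements 2 and 3 also hold for a diagonal matrix of order at most $2k+2$, with a suitable right-hand side.

The optimality of exact CG now gives, for every polynomial $\varphi$ of degree at most $k$ with $\varphi(0)=1$,

$$\|r_k\|_{A^{-1}}\le e^{2\delta}\max_{\lambda\in\Sigma_\delta}|\varphi(\lambda)|\;\|b\|_{A^{-1}}.\tag{3}$$

**Theorem 2 (Chebyshev rate).** There are absolute constants $c_1,C_1>0$ with the following property. Let $0<\tau<1$ and $\varepsilon\kappa\log(e/\tau)\le c_1$. Put $\delta=C_1\varepsilon\kappa\log(e/\tau)$. Then for some

$$k\le\Big\lceil\tfrac12(1+\delta)\sqrt\kappa\,\log(2/\tau)\Big\rceil$$

we have $\|r_k\|_{A^{-1}}\le\tau\|b\|_{A^{-1}}$ and $\|x_*-x_k\|_A\le(\tau+\delta)\|x_*\|_A$.

Three consequences are immediate.

- Take $\tau=\varepsilon\kappa$. Whenever $\varepsilon\kappa$ is below an absolute constant, CG converges at the Chebyshev rate to relative error $O(\varepsilon\kappa\log(1/(\varepsilon\kappa)))$.
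- Relative error $2\tau$ at this rate requires only $\log_2(\kappa/\tau)+\log_2\log(e/\tau)+O(\log 2n)$ bits.
- The updated residual falls by a factor $\exp(-\Omega(1/(\varepsilon\kappa)))$ in the $A^{-1}$-norm. That it becomes negligible is an assumption in analyses of attainable accuracy such as [G2].

**Proposition 3 (sharpness).** In the model (1):

1. If $\varepsilon\kappa\ge1$, CG can break down at the first step. For any $\varepsilon$, it can terminate with relative error $\varepsilon\kappa/(1+\varepsilon\kappa)$.
2. Let $k\ge2$ and $0<k\varepsilon\kappa\le1/4$. There is a run with $n=3$ such that every positive definite problem reproducing its step lengths and residual norms through step $k$ has a spectral point at most $(1-k\varepsilon\kappa/4)\ell$.

Since $\Lambda_k\le k$, the bound $\delta=O(\varepsilon\kappa\Lambda_k)$ is attained. This is sharpness in the error model, at the bottom of the spectrum. I do not claim that a particular IEEE implementation attains it. The absolute constants are not optimized.

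### 1.4 The idea

Koskela and Jarlebring [KJ] turn a forced linear system into an unforced one by attaching an infinite auxiliary chain. The chain has Hessenberg structure, so finitely many Krylov steps on the infinite operator see only a finite part of it.

We use this idea with the rounding errors as the forcing. We write down an infinite banded operator in two parts. A finite head records the computed coefficients. The tail is a chain of copies of $A$, coupled through the current residual and search direction. The first $k$ exact CG steps see only the head. An exact step changes the operator by a unitary equivalence, and a rounding error changes it slightly.

Enlarging the space to explain rounding errors goes back to [G1, P2] and also underlies [Ch, Si]. Lemma 4 below is an isospectral refactorization in the spirit of Moser and Veselov [MV]. Deriving properties of CG from local relations alone is in the spirit of [ST, KV].

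## 2. The infinite operator

A *state at level $k$* consists of:

- vectors $w,r\in\mathbb R^n$, with $r\ne0$;
- positive weights $\rho_0,\dots,\rho_k$ and $d_0,\dots,d_{m-1}$, where $m=k$ (*type I*) or $m=k+1$ (*type II*).

Write $E=r^TA^{-1}r$. In the application, $r$ is a residual and $w$ is a search direction scaled by a squared residual norm.

The Hilbert space of the state consists of the vectors $z=(\xi_0,\dots,\xi_k;y_0,y_1,\dots)$, with $\xi_j\in\mathbb R$, $y_i\in\mathbb R^n$ and

$$\|z\|^2=\sum_{j\le k}\xi_j^2/\rho_j+\sum_{i\ge0}\|y_i\|^2<\infty.$$

Extend the sequence $\xi$, and define its differences, by

$$\xi_{k+1+i}=r^Ty_i,\qquad \zeta_i=\xi_{m+i}-\xi_{m+i+1}\qquad(i\ge0).$$

The *operator $H$ of the state* is the bounded positive semidefinite operator with

$$\langle Hz,z\rangle=\sum_{j<m}\frac{(\xi_j-\xi_{j+1})^2}{d_j}+\sum_{i\ge0}\|y_i+\zeta_iw\|_A^2.\tag{4}$$

Thus $H=M^*M$, where $Mz=\big((\xi_j-\xi_{j+1})_{j<m};(y_i+\zeta_iw)_{i\ge0}\big)$ and the target space of $M$ has the weighted norm shown in (4).

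There are two *exact steps*.

- **Residual step** (type I to type II). Set $d_k=1/(w^TAw)$ and replace $r$ by $r^+=r-d_kAw$. We require $w\ne0$ and $r^+\ne0$.
- **Direction step** (type II to type I at level $k+1$). Set $\rho_{k+1}=\|r\|^2$ and replace $w$ by $w^+=w+r/\rho_{k+1}$.

**Lemma 4.** A residual step does not change $H$. A direction step conjugates $H$ by a unitary map that preserves the extended sequence $\xi$.

*Proof.* For the residual step, write $y_i=y_i^\perp+\nu_iw$ with $w^TAy_i^\perp=0$. The new extended sequence is $\xi^+_{k+1+i}=\xi_{k+1+i}-\nu_i$. Put $e_i=\xi_{k+i}-\xi^+_{k+i+1}$.

The $i$th tail vector in (4) is $y_i^\perp+e_iw$ before the step and $y_i^\perp+e_{i+1}w$ after it. The new head term is $e_0^2/d_k=\|e_0w\|_A^2$. So the two sums are equal.

For the direction step, map $z$ to $(\xi_0,\dots,\xi_{k+1};y_0^+,y_1^+,\dots)$, where $y_i^+=y_i-\zeta_ir/\rho_{k+1}$. Then $r^Ty_i^+=\xi_{k+2+i}$, so the extended sequence is unchanged.

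This map fixes the components of the $y_i$ orthogonal to $r$. It shifts the components along $r$ by one place, moving the first into the head. Hence it is unitary. Finally, $y_i^++\zeta_iw^+=y_i+\zeta_iw$, so (4) is preserved. ∎

The same calculation applies with an empty head, $w=0$ and $r=b$, where (4) is the form of $A_\infty$. Define the *initial state* to be of type I and level $0$, with $r=b$, $\rho_0=\|b\|^2$ and $w=b/\rho_0$. Its operator is therefore unitarily equivalent to $A_\infty$, and the functional $\xi_0$ corresponds to the vector $(b,0,0,\dots)$.

For $j\le k$, let $\hat r_j$ be the vector with $\langle\hat r_j,z\rangle=\xi_j$. Then $\|\hat r_j\|^2=\rho_j$.

**Lemma 5.** Consider a type I state at level $k$ whose operator $H$ is positive definite. Exact CG for $H$ with right-hand side $\hat r_0$ has residuals $\hat r_0,\dots,\hat r_k$ and step lengths $d_j/\rho_j$ for $j<k$. If $\omega=w^Tr$ satisfies $|\omega-1|\le1/20$, then

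$$E/\omega^2\le\langle\hat r_k,H^{-1}\hat r_k\rangle\le E/(2\omega-1).\tag{5}$$

*Proof.* Let $\hat w_j=\sum_{i\le j}\hat r_i/\rho_i$. This vector has $\xi_0=\dots=\xi_j=1$ and all other coordinates zero. For $j<k$, (4) gives

$$H\hat w_j=(\hat r_j-\hat r_{j+1})/d_j,\qquad\langle H\hat w_j,\hat w_j\rangle=1/d_j.$$

So $\hat r_j$ and $\hat p_j=\rho_j\hat w_j$ satisfy the CG recurrences with step lengths $d_j/\rho_j$.

The middle term of (5) equals $\sup_{z\ne0}\xi_k^2/\|Mz\|^2$. Put $y_i'=y_i+\zeta_iw$. Then $r^Ty_i'=\omega\xi_{k+i}-(\omega-1)\xi_{k+i+1}$, so

$$\xi_k=\omega^{-1}\sum_{i\ge0}(1-1/\omega)^i\,r^Ty_i'.$$

Cauchy–Schwarz and $|r^Ty_i'|\le\sqrt E\,\|y_i'\|_A$ give the upper bound.

For the lower bound take $\xi_0=\dots=\xi_k=1$, $y_0=\omega A^{-1}r/E-w$, and $y_i=0$ for $i\ge1$. Then $r^Ty_0=0$ and $\|Mz\|^2=\omega^2/E$. ∎

## 3. A maximum principle

Fix a state and $\sigma\in[\ell,L]$. Put $G=(A+\sigma)^{-1}$ and

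$$\alpha=r^TGr,\qquad\beta=\sigma w^TAGw,\qquad\gamma_0=w^TAGr,\qquad\gamma=\gamma_0+m-k.$$

The head enters through the positive number

$$h=\min\Big\{\sum_{j<m}\frac{(\xi_j-\xi_{j+1})^2}{d_j}+\sigma\sum_{j\le k}\frac{\xi_j^2}{\rho_j}\ :\ (\xi_0,\dots,\xi_m)\in\mathbb R^{m+1},\ \xi_m=1\Big\}.$$

Define

$$X=\gamma+\alpha h,\qquad Y=1-\gamma+\beta/h,\qquad\omega=w^Tr+m-k.$$

The *defect* of the state is

$$\chi=\max_{\ell\le\sigma\le L}\max\{|X-1|,\ |Y-1|,\ |\omega-1|\}.$$

The initial state has $h=\sigma/\rho_0$, $\gamma=1-\alpha h$, $\beta=\gamma h$ and $\omega=1$. So its defect is zero.

**Lemma 6.** Exact steps do not increase the defect.

*Proof.* Both steps preserve $\omega$. For a residual step with $d=d_k$, the identity $w^TAGAw=1/d-\beta$ gives

$$\alpha^+=\alpha-d(2\gamma-1)-d^2\beta,\quad\beta^+=\beta,\quad\gamma^+=\gamma+d\beta,\quad 1/h^+=1/h+d.$$

Substitution shows that $Y$ is unchanged, and so is

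$$(X-Y)/h=\alpha+(2\gamma-1)/h-\beta/h^2.$$

Since $0<h^+<h$, the number $X^+$ lies between $X$ and $Y$.

For a direction step, put $\nu=\sigma/\|r\|^2$. The identity $r^TAGr=\|r\|^2-\sigma\alpha$ gives

$$\alpha^+=\alpha,\quad\beta^+=\beta+\nu(2\gamma-1)-\nu^2\alpha,\quad\gamma^+=\gamma-\nu\alpha,\quad h^+=h+\nu.$$

Now $X$ is unchanged, and so is

$$h(X-Y)=\alpha h^2+(2\gamma-1)h-\beta.$$

Since $h^+>h$, the number $Y^+$ lies between $X$ and $Y$. ∎

Call a state *good* if $\chi\le1/20$. Put $\Phi=\alpha\beta-\gamma(1-\gamma)$. The numbers $\alpha h=X-\gamma$ and $\beta/h=Y-1+\gamma$ are nonnegative, and multiplying them gives

$$\Phi=(X-1)\gamma+(Y-1)(1-\gamma)+(X-1)(Y-1).$$

Hence every good state satisfies

$$\alpha h+\beta/h\le1.1,\quad\alpha\beta\le0.55^2,\quad-0.05\le\gamma\le1.05,\quad|\gamma_0|\le1.05,\quad|\Phi|\le\tfrac1{16}.\tag{6}$$

For every state,

$$\ell E/2\le\sigma\alpha,\qquad\alpha\le E,\qquad\ell E\le\|r\|^2\le LE.\tag{7}$$

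At $\sigma=\ell$ we have $\alpha\ge E/2$ and $\beta\ge\ell\|w\|^2/2$. So every good state also satisfies

$$\|w\|\le1.1/\sqrt{\ell E}.\tag{8}$$

## 4. Perturbing a state

We use three *moves*. Each leaves the weights, and hence the Hilbert space, unchanged.

| Move | Allowed in | Size $\mu$ |
|---|---|---|
| (a) $w\to w+f$ | type I with $\rho_k=\lVert r\rVert^2$ | $\lVert f\rVert\sqrt{LE}$ |
| (b) $r\to r+g$ | type I | $\lVert g\rVert/\sqrt{\ell E}$ |
| (c) $w\to e^{\psi}w$ | either type | $\lvert\psi\rvert$ |

**Lemma 7.** Apply a move of size $\mu\le1/400$ to a state with $\chi\le1/40$. The defect increases by at most $5\mu$, and the operator changes by at most $8\mu$ in $\operatorname{dist}$.

*Proof.* Follow the path $w+tf$, $r+tg$ or $e^{t\psi}w$, for $0\le t\le1$. Dots denote derivatives in $t$, and all quantities refer to the current point of the path.

In case (b), $\sqrt E$ stays at least $1-\mu$ times its initial value. By (7),

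$$\|g\|\le1.01\mu\sqrt{\ell E}\le1.5\mu\sqrt{\sigma\alpha}.\tag{9}$$

*Step 1: the defect.* While the state is good, (6)–(9) give the following bounds.

(a) Here $\alpha$ and $h$ are constant, and $|\dot\gamma|,|\dot\omega|\le\|f\|\|r\|\le\mu$. Since $h\ge\sigma/\|r\|^2$,
$$|\dot\beta|/h\le2\sqrt{\beta/h}\,\sqrt{\sigma/h}\,\|f\|\le2.1\mu.$$

(b) Here $\beta$ and $h$ are constant, and
$$|\dot\gamma|\le\|g\|\sqrt{\beta/\sigma}\le\mu,\qquad|\dot\alpha|h\le2h\|g\|\sqrt{\alpha/\sigma}\le3.3\mu,\qquad|\dot\omega|\le\|w\|\|g\|\le1.2\mu.$$

(c) Here $\alpha$ and $h$ are constant, $|\dot\gamma|,|\dot\omega|\le1.05\mu$, and $|\dot\beta|/h\le2.2\mu$.

So $X$, $Y$ and $\omega$ move at speed at most $5\mu$. Since $1/40+5\mu<1/20$, the whole path is good by continuity. This proves the first claim.

*Step 2: two estimates for good states.* Put $Q(z)=\|Mz\|^2+\sigma\|z\|^2$. For $v$ in the target space of $M$, put

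$$|v|_\sigma^2=\inf_{z'}\big(\|v-Mz'\|^2+\sigma\|z'\|^2\big)\le\|v\|^2.$$

We claim that, for every $z$ and every square-summable real sequence $c$,

$$\|\zeta\|^2\le6\alpha Q(z),\qquad\big|(0;(c_iw)_i)\big|_\sigma^2\le1.5\,\|c\|^2/\alpha.\tag{10}$$

Completing the square gives, for $y\in\mathbb R^n$ and real $\nu$,

$$\|y+\nu w\|_A^2+\sigma\|y\|^2=\|y+\nu AGw\|_{A+\sigma}^2+\beta\nu^2\ge\frac{(r^Ty+\gamma_0\nu)^2}{\alpha}+\beta\nu^2.\tag{11}$$

In both types of state, $r^Ty_i+\gamma_0\zeta_i=\gamma\xi_{m+i}+(1-\gamma)\xi_{m+i+1}$. Therefore

$$\alpha\big(\|y_i+\zeta_iw\|_A^2+\sigma\|y_i\|^2\big)\ge\gamma\xi_{m+i}^2+(1-\gamma)\xi_{m+i+1}^2+\Phi\zeta_i^2.$$

The head contributes at least $h\xi_m^2$ to $Q(z)$. Sum over $i$ and use $\|\zeta\|^2\le4\sum_{j\ge m}\xi_j^2$:

$$\alpha Q(z)\ge X\xi_m^2+\sum_{j>m}\xi_j^2+\Phi\|\zeta\|^2\ge\Big(\frac{0.95}{4}-\frac1{16}\Big)\|\zeta\|^2\ge\frac{\|\zeta\|^2}{6}.$$

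For the second estimate, let $y=AGw-(\gamma_0/\alpha)Gr$ and $z'=(0;(c_iy)_i)$. Since $r^Ty=0$, we have $Mz'=(0;(c_iy)_i)$. The equality in (11), with $\nu=-1$, gives

$$\|w-y\|_A^2+\sigma\|y\|^2=(\gamma_0^2+\alpha\beta)/\alpha\le1.5/\alpha.$$

This proves (10).

*Step 3: the derivative of $M$.* In each case,

$$|\dot Mz|_\sigma\le4\mu\sqrt{Q(z)}.\tag{12}$$

(a) Here $\dot Mz=(0;(\zeta_if)_i)$. Its norm is at most $\sqrt L\|f\|\sqrt{6\alpha Q}\le\mu\sqrt{6Q}$.

(b) The head of $M$ does not involve $r$ in type I. So $\dot Mz=(0;(c_iw)_i)$ with $c_i=g^Ty_{i-1}-g^Ty_i$ and $y_{-1}=0$. By (9), $\|c\|\le2\|g\|\sqrt{Q/\sigma}\le3\mu\sqrt{\alpha Q}$. Now apply the second estimate in (10).

(c) Here $\dot Mz=\psi\,(0;(\zeta_iw)_i)$. The two estimates in (10) give $|\dot Mz|_\sigma\le3\mu\sqrt Q$.

*Step 4: the resolvent.* Let $F=\sigma(H+\sigma)^{-1}$. For a unit vector $e$, put $z=(H+\sigma)^{-1}e$. Then

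$$\langle\dot Fe,e\rangle=-2\sigma\langle\dot Mz,Mz\rangle,\qquad Q(z)\le\frac1\sigma,\qquad\|Mz\|^2+\frac{\|Hz\|^2}{\sigma}=\frac{\langle Hz,e\rangle}{\sigma}\le\frac1\sigma.$$

For every $z'$,

$$\langle\dot Mz,Mz\rangle=\langle\dot Mz-Mz',Mz\rangle+\langle z',Hz\rangle.$$

Cauchy–Schwarz and (12) give $|\langle\dot Mz,Mz\rangle|\le|\dot Mz|_\sigma/\sqrt\sigma\le4\mu/\sigma$. Since $\dot F$ is self-adjoint, $\|\dot F\|\le8\mu$. Integrating over $t$ finishes the proof. ∎

**Lemma 8.** If $\operatorname{dist}(H,A_\infty)\le\delta_0\le1/4$, then $\operatorname{spec}H\subset\Sigma_{5\delta_0}$.

*Proof.* Let $\hat\lambda\in\operatorname{spec}H$, and let $\sigma$ be the nearest point of $[\ell,L]$. By self-adjointness, some eigenvalue $\lambda$ of $A$ satisfies

$$\Big|\frac{\sigma}{\hat\lambda+\sigma}-\frac{\sigma}{\lambda+\sigma}\Big|\le\delta_0.$$

If $\hat\lambda\in[\ell,L]$, then $\sigma=\hat\lambda$. Otherwise monotonicity lets us take $\lambda=\sigma$. In both cases $|\lambda-\hat\lambda|\le2\delta_0(\lambda+\hat\lambda)$. Hence $|\log(\hat\lambda/\lambda)|\le2\operatorname{artanh}(2\delta_0)\le5\delta_0$. ∎

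## 5. The computed iteration

From now on $\varepsilon\kappa\le10^{-5}$. The symbol $\lesssim$ hides absolute constants that do not depend on $c_0$ or $C_0$. Put $w_{-1}=0$ and

$$w_j=\frac{p_j}{\tilde\rho_j},\qquad D_j=\frac1{w_j^TAw_j},\qquad\Delta_j=a_j\rho_j,\qquad\theta_j=\frac{\Delta_j}{D_j}.$$

**Lemma 9 (local errors).** If $r_j\neq0$, then

$$w_j=w_{j-1}+r_j/\rho_j+f_j,\qquad\|f_j\|\le3\varepsilon\big(\|w_{j-1}\|+1/\|r_j\|\big).\tag{13}$$

If also $p_j\ne0$, then $a_j$ is defined and positive, and

$$|\log\theta_j|\le5\varepsilon LD_j\|w_j\|^2\le5\varepsilon\kappa,\tag{14}$$

$$r_{j+1}=r_j+g_j-\Delta_jAw_j,\qquad\|g_j\|\le\varepsilon\|r_j\|+4\varepsilon LD_j\|w_j\|.\tag{15}$$

*Proof.* We have $|\tilde\rho_j-\rho_j|\le\varepsilon\rho_j$. Dividing the direction update by $\tilde\rho_j$ gives

$$\|f_j\|\le(2\varepsilon+\varepsilon^2)\|w_{j-1}\|+\frac{2\varepsilon}{(1-\varepsilon)\|r_j\|},$$

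which implies (13).

Next, $\mathrm{fl}(p_j^Tq_j)=(1+e_2)\,p_j^TAp_j$, where $|e_2|\le(2\varepsilon+\varepsilon^2)LD_j\|w_j\|^2$ and $1\le LD_j\|w_j\|^2\le\kappa$. So this denominator is positive. Also $\theta_j=(\rho_j/\tilde\rho_j)(1+e_1)/(1+e_2)$ with $|e_1|\le\varepsilon$, which gives (14).

Finally, (1) gives

$$\|r_{j+1}-r_j+a_jAp_j\|\le\varepsilon\|r_j\|+(2\varepsilon+\varepsilon^2)La_j\|p_j\|.\tag{16}$$

Since $a_jp_j=(\tilde\rho_j/\rho_j)\Delta_jw_j$, this implies (15). ∎

Let $\mathcal S_j$ be the type I state at level $j$ with vectors

$$w=w_{j-1}+r_j/\rho_j,\qquad r=r_j,$$

and weights $\rho_i=\|r_i\|^2$ and $d_i=\theta_i\Delta_i$. Let $\chi_j$ be its defect. Then $\mathcal S_0$ is the initial state, so $\chi_0=0$.

Define the *progress* and the *cost* of step $j$, and the total cost, by

$$\pi_j=D_j/E_j,\qquad s_j=\varepsilon(\sqrt\kappa+\kappa\pi_j),\qquad S_k=\sum_{j<k}s_j.$$

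**Lemma 10 (one computed step).** Suppose that $r_j\ne0$ and $\chi_j\le1/80$. Then step $j$ does not break down, $\pi_j\le2$, and $\|w_j\|\le1.1/\sqrt{\ell E_j}$. With $E_j'=\|r_j+g_j\|_{A^{-1}}^2$,

$$|\log(E_j'/E_j)|\le11s_j,\qquad E_j'=E_{j+1}+(1+\eta_j)\Delta_j,\qquad|\eta_j|\le2\chi_j+160s_j,\tag{17}$$

$$E_{j+1}\le E_j\exp(11s_j-\pi_j/2).\tag{18}$$

If $r_{j+1}\ne0$, then $\chi_{j+1}\le\chi_j+150s_j$. In that case the operators of $\mathcal S_j$ and $\mathcal S_{j+1}$ are within $240s_j$ in $\operatorname{dist}$, after a unitary identification that preserves $\xi_0$.

*Proof.* Starting from $\mathcal S_j$, perform the following six operations.

1. Add $f_j$ to $w$, which gives $w_j$.
2. Add $g_j$ to $r$.
3. Multiply $w$ by $1/\theta_j$.
4. Take a residual step. The new weight is $\theta_j^2D_j=\theta_j\Delta_j$. By (15), the new residual is $r_{j+1}$.
5. Multiply $w$ by $\theta_j$, which restores $w_j$.
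6. Take a direction step. The result is $\mathcal S_{j+1}$.

If $r_{j+1}=0$, stop after operation 2.

By (7) and (8) for $\mathcal S_j$, we have $\|w_{j-1}\|\le2.1/\sqrt{\ell E_j}$. So operation 1 has size at most $10\varepsilon\sqrt\kappa$, by (13). Lemma 7 shows that the resulting state is good.

This gives the bound on $\|w_j\|$, and also $w_j^Tr_j\ge0.95$. In particular $p_j\ne0$, so there is no breakdown. By Cauchy–Schwarz, $\pi_j\le(w_j^Tr_j)^{-2}\le2$. Hence $s_j\le3\varepsilon\kappa$.

By (15), operation 2 has size at most $\varepsilon\sqrt\kappa+4.4\,\varepsilon\kappa\pi_j\le5s_j$. By (14), operations 3 and 5 each have size at most $6.05\,\varepsilon\kappa\pi_j\le7s_j$. The four sizes sum to at most $30s_j\le9\cdot10^{-4}$.

So the defect stays below $1/40$ throughout, and Lemmas 4, 6 and 7 apply in turn. They give the last two claims.

The first bound in (17) follows from the size of operation 2. Expanding $E_{j+1}$ with (15) gives

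$$1+\eta_j=2w_j^T(r_j+g_j)-\theta_j.$$

After operation 2 the defect is at most $\chi_j+75s_j$. Also $|\theta_j-1|\le8s_j$. This proves the bound on $\eta_j$.

In particular $(1+\eta_j)\Delta_j\ge D_j/2$. Therefore $E_{j+1}\le E_j\big((1+5s_j)^2-\pi_j/2\big)$, which implies (18). ∎

**Lemma 11 (the exact problem).** Suppose that $r_0,\dots,r_k\ne0$ and $S_k\le1/12000$. Then $\chi_j\le150S_j\le1/80$ for all $j\le k$. Statements 1–3 of Theorem 1 hold with some $\delta\lesssim S_k$.

*Proof.* The defect bounds follow from Lemma 10 by induction. Use the unitary identifications to regard the operator of $\mathcal S_k$ as acting on $\ell^2(\mathbb R^n)$. It is within $240S_k$ of $A_\infty$ in $\operatorname{dist}$, and $\hat r_0=(b,0,0,\dots)$.

Now change each weight $d_j=\theta_j\Delta_j$ to $\Delta_j$, along the path $d_j=\theta_j^{1-t}\Delta_j$. Call the resulting operator $\hat A$. Along this path,

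$$|\langle\dot Hz,z\rangle|\le\max_j|\log\theta_j|\,\langle Hz,z\rangle\le7S_k\langle Hz,z\rangle.$$

In the notation of Step 4 of Lemma 7, $|\langle\dot Fe,e\rangle|=\sigma|\langle\dot Hz,z\rangle|\le7S_k$. So $\operatorname{dist}(\hat A,A_\infty)\le247S_k$, and Lemma 8 gives statement 1. In particular $\hat A$ is positive definite.

Lemma 5 gives statement 2, because $\Delta_j/\rho_j=a_j$.

Let $\hat E_j=\langle\hat r_j,\hat A^{-1}\hat r_j\rangle$ be the squared error of the exact run, and put $\nu_j=|\log(\hat E_j/E_j)|$. By (5), $\nu_k\lesssim S_k$. Exact CG satisfies $\hat E_j=\hat E_{j+1}+\Delta_j$. Comparison with (17) gives

$$\nu_j\le\max\{\nu_{j+1},|\log(1+\eta_j)|\}+11s_j.$$

Each $|\eta_j|$ is $\lesssim S_k$ and at most $0.03$. Backward induction gives $\nu_j\lesssim S_k$ for all $j\le k$, which is statement 3. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

*The total cost.* Suppose that $S_{k-1}\le1/12000$. This holds for $k=1$. By Lemmas 10 and 11, step $k-1$ does not break down.

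Each $\pi_j$ is at most $2$. Summing (18) gives $\sum_{j<k-1}\pi_j\le2\log(E_0/E_{k-1})+22S_{k-1}$. Together these imply

$$\sum_{j<k}\pi_j\le3\Lambda_k.$$

For exact CG with condition number $\hat\kappa$, the classical Chebyshev bound on the relative error after $j$ steps is

$$2\Big(\frac{\sqrt{\hat\kappa}-1}{\sqrt{\hat\kappa}+1}\Big)^j\le2e^{-2j/\sqrt{\hat\kappa}}.\tag{19}$$

Apply this to the exact problem given by Lemma 11 at level $k-1$, for which $\hat\kappa\lesssim\kappa$. We obtain

$$k\lesssim\sqrt\kappa\Big(1+\max_{j<k}\log(E_0/E_j)\Big).$$

Trivially $k\le\sqrt\kappa\,k$ as well, so $k\lesssim\sqrt\kappa\,\Lambda_k$. Therefore

$$S_k=\varepsilon k\sqrt\kappa+\varepsilon\kappa\sum_{j<k}\pi_j\le C_2\,\varepsilon\kappa\Lambda_k\tag{20}$$

for an absolute constant $C_2$.

Choose $c_0\le\min\{10^{-5},1/(12000C_2)\}$. Then $S_k\le1/12000$. Since $\Lambda_k$ is nondecreasing, induction proves (20) under the hypothesis of the theorem. Lemma 11 now gives statements 1–3.

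*The residual gap.* Put $T_j=\sum_{i<j}\pi_i$. By (18), $E_j\le2E_0e^{-T_j/2}$. By Lemma 10,

$$a_j\|p_j\|\lesssim D_j\|w_j\|\lesssim\pi_j\sqrt{E_j/\ell}.$$

Since $\pi_j\le2$, we have $\sum_j\pi_je^{-T_j/4}\le e^{1/2}\int_0^\infty e^{-T/4}\,dT$. Hence

$$\sum_{j<k}a_j\|p_j\|\lesssim\sqrt{E_0/\ell}.$$

As $k\varepsilon\le S_k\le1$, it follows from (1) that $\|x_j\|\lesssim\sqrt{E_0/\ell}$ for $j\le k$.

The vector $b-Ax_j-r_j$ is zero for $j=0$. By (1) and (16), step $j$ changes it in the $A^{-1}$-norm by at most

$$\varepsilon\sqrt L\big(\|x_j\|+a_j\|p_j\|\big)+\frac{\varepsilon}{\sqrt\ell}\big(\|r_j\|+3La_j\|p_j\|\big).$$

The sum over $j<k$ is $\lesssim\varepsilon(k\sqrt\kappa+\kappa)\sqrt{E_0}\lesssim\varepsilon\kappa\Lambda_k\sqrt{E_0}$. Since $\sqrt{E_0}=\|x_*\|_A$, this proves (2).

*A finite matrix.* The quantities in statements 2 and 3 depend only on the moments of orders $-1,0,\dots,2k$ of the spectral measure of $(\hat A,\hat r_0)$. By Carathéodory's theorem, a positive measure with at most $2k+2$ atoms in $\operatorname{spec}\hat A$ has the same moments. Take the atoms as diagonal entries, and the square roots of their masses as the right-hand side. ∎

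### Proof of Theorem 2

Suppose that $E_j>\tau^2E_0$ for all $j<k$. Then $\Lambda_k\le2\log(e/\tau)$. If $c_1\le c_0/2$, Theorem 1 applies at step $k$, with backward error at most $\delta_1=2C_0\varepsilon\kappa\log(e/\tau)$.

If also $E_k>\tau^2E_0$, then statements 1 and 3 and (19) give

$$\tau<2e^{2\delta_1}\exp\big(-2ke^{-\delta_1}/\sqrt\kappa\big).$$

For a suitable absolute constant $C_1$, it follows that

$$k<\tfrac12e^{\delta_1}\sqrt\kappa\,\big(\log(2/\tau)+2\delta_1\big)\le\tfrac12(1+\delta)\sqrt\kappa\log(2/\tau).$$

So the first index with $E_k\le\tau^2E_0$ exists and satisfies the stated bound. At that index, (2) gives the bound on the true error. ∎

### Proof of Proposition 3

For statement 1, let $Ab=\ell b$ and let all operations except the matrix–vector product be exact. If $\varepsilon\kappa\ge1$, then $\mathrm{fl}(Ab)=0$ is allowed, and CG breaks down. The value $\mathrm{fl}(Ab)=(\ell+\varepsilon L)b$ is always allowed. It gives $r_1=0$ and $x_1=x_*/(1+\varepsilon\kappa)$.

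For statement 2, take $A=\operatorname{diag}(1,1,\kappa)$, $b=e_1$ and $\vartheta=\varepsilon\kappa$. Identify the first two coordinates with $\mathbb C$. For $p$ in this plane let $\mathrm{fl}(Ap)=(1+i\vartheta)p$, and let all other operations be exact. This satisfies (1).

Induction gives

$$p_j=(1+ij\vartheta)r_j,\qquad a_j=\frac1{1+j^2\vartheta^2},\qquad r_{j+1}=\frac{-i(j+1)\vartheta}{1-ij\vartheta}\,r_j.$$

Consider any exact CG run with the same $a_j$ and $\rho_j$. In the orthonormal basis of its normalized residuals $0,\dots,k-1$, the compression of its operator is tridiagonal. The entries are

$$T_{jj}=\frac1{a_j}+\frac{\rho_j}{\rho_{j-1}a_{j-1}}=1+2j^2\vartheta^2,\qquad|T_{j-1,j}|=\frac{\sqrt{\rho_j/\rho_{j-1}}}{a_{j-1}}\ge j\vartheta$$

for $j\ge1$, and $T_{00}=1$.

Take $j=k-1$. The last $2\times2$ principal submatrix has a Rayleigh quotient at most

$$1+2j^2\vartheta^2-j\vartheta\le1-j\vartheta/2\le1-k\vartheta/4.$$

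So the operator has a spectral point at or below this value. ∎

## 7. Preconditioning

Let $B$ be a symmetric positive definite preconditioner. Suppose that the computed value $v$ of $B^{-1}r$ satisfies $\|v-B^{-1}r\|_B\le\varepsilon'\|r\|_{B^{-1}}$.

In the variables $B^{1/2}x_j$, $B^{1/2}p_j$ and $B^{-1/2}r_j$, preconditioned CG is the iteration of §1.1 for the matrix $B^{-1/2}AB^{-1/2}$. The change of variables multiplies the accuracies in (1) by at most $\kappa(B)$. The preconditioner error adds $O(\varepsilon')$ to the relative errors in $\tilde\rho_j$, in $p_0$ and in the direction update.

Theorems 1 and 2 therefore hold for preconditioned CG, with $\kappa$ replaced by $\kappa(B^{-1/2}AB^{-1/2})$ and $\varepsilon$ replaced by $O(\varepsilon\kappa(B)+\varepsilon')$.
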